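\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=23mm,a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{define}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\title{Bi-Lipschitz extension from Delone sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $d\geq 2$ we show that every bi-Lipschitz mapping from a Delone set in $\R^d$ into $\R^d$ extends to a bi-Lipschitz homeomorphism of $\R^d$. This solves a problem of Alestalo, Trotsenko and V\"ais\"al\"a, previously settled in the plane. Further, we prove the same for simply connected nilpotent Lie groups, and show that every quasi-isometry between such groups lies at bounded distance from a bi-Lipschitz homeomorphism.
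\end{abstract}

\section{Introduction}

A Delone set is a discrete sample of a space: its points are uniformly separated and leave no large holes. Such sets describe the positions of atoms in the theory of quasicrystals, and they carry the large scale geometry of a space in geometric group theory; see \cite{SS} for a survey. Answering a question of Furstenberg and Gromov, Burago and Kleiner \cite{BK} and McMullen \cite{McM} found Delone sets in $\R^d$, $d\geq2$, with no bi-Lipschitz bijection onto $\Z^d$. Their proofs turn a bijection of discrete sets into a continuous mapping by passing to a limit.

This paper concerns the question of whether the bijection is itself the restriction of a bi-Lipschitz homeomorphism. The problem goes back to Alestalo, Trotsenko and V\"ais\"al\"a \cite{ATV}; see \cite{DK1,DK2} for its history.

\begin{question}\label{q:main}
Given $d\geq2$ and a Delone set $Y\subset\R^d$, does every bi-Lipschitz mapping $Y\to\R^d$ extend to a bi-Lipschitz homeomorphism of $\R^d$?
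\end{question}

Dimension one must be excluded, since a transposition of two integers has no injective continuous extension. Mappings whose bi-Lipschitz constant is close to $1$ are treated in \cite{ATV}. Navas \cite{Nav} showed that every linearly repetitive Delone set is carried onto $\Z^d$ by some bi-Lipschitz homeomorphism of $\R^d$, and he posed a planar form of Question~\ref{q:main} in the problem list \cite{Adi}. The strongest previous results are due to Dymond and Kalu\v{z}a. They answered the question positively for $d=2$, with a polynomial bound on the constant of the extension \cite{DK1}, and reduced it in every dimension to the case $Y=\Z^d$ \cite{DK2}. To our knowledge it has remained open for each $d\geq3$.

Our starting point is the work of Bhat and Dymond \cite{BD}, who develop the strategy of \cite{BK,McM} on the whole of $\R^d$ in place of a cube. In outline, they rule out a bijection between two Delone sets as follows.
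\begin{enumerate}[(A)]
\item Extend the bijection to a mapping $f$ of $\R^d$, which need not be injective. Show that the rescalings $x\mapsto T^{-1}f(Tx)$ converge, along a sequence $T\to\infty$, to a proper Lipschitz mapping of the entire space.
\item Show that this limit would solve a pushforward equation that has no solution.
\end{enumerate}
We use step (A) to construct mappings. For bi-Lipschitz data the limit is a bi-Lipschitz homeomorphism, and this remains true if the centre of the rescaling is allowed to move. Hence there is a single scale at which the data resemble a bi-Lipschitz homeomorphism around every point. This leads to the following method.
\begin{enumerate}[(A$'$)]
\item By rescaling, find $T$ such that on every ball of radius $6T$ the mapping $f$ is very close, relative to $T$, to a locally bi-Lipschitz embedding.
\item Glue these local models into one bi-Lipschitz homeomorphism at bounded distance from $f$.
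\item Correct the values of this homeomorphism on the Delone set.
\end{enumerate}
Step (B$'$) rests on Sullivan's deformation theorem for Lipschitz embeddings \cite{Sul}. We apply it to one family of disjoint balls at a time, a scheme that we take from the work of Tukia and V\"ais\"al\"a on quasiconformal extension \cite{TV81,TV82}. Step (C$'$) is elementary, and Euclidean statements of this kind appear in \cite{DK2,Nav}. The outcome is a positive answer to Question~\ref{q:main}.

\begin{thm}\label{thm:main}
Let $d\geq2$, $L\geq1$ and let $Y\subset\R^d$ be an $(s,S)$-Delone set. Then every $L$-bi-Lipschitz mapping $Y\to\R^d$ extends to a $K$-bi-Lipschitz homeomorphism of $\R^d$, where $K$ depends only on $d$, $L$ and $S/s$.
\end{thm}

In particular, two Delone sets in $\R^d$ are bi-Lipschitz equivalent if and only if a bi-Lipschitz homeomorphism of $\R^d$ carries one onto the other. Step (A$'$) uses compactness, so we obtain no explicit bound for $K$. In the plane, the estimate of \cite{DK1} therefore says more.

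The method does not need exact dilations, and we carry it out in a wider setting. Throughout the paper, $G$ and $G'$ are connected, simply connected nilpotent Lie groups with left-invariant Riemannian distances $\varrho$ and $\varrho'$. Except in Corollary~\ref{cor:qi}, they have the same dimension $d\geq2$. Delone sets in such groups are studied in \cite{DKLL}.

\begin{define}
Let $L\geq1$ and $A\geq0$. A mapping $f\colon G\to G'$, not necessarily continuous, is an \emph{$(L,A)$-quasi-isometric embedding} if
\[
L^{-1}\varrho(x,y)-A\leq\varrho'(f(x),f(y))\leq L\varrho(x,y)+A\qquad\text{for all }x,y\in G.
\]
It is a \emph{quasi-isometry} if, in addition, all of $G'$ lies within a bounded distance of $f(G)$.
\end{define}

\begin{thm}\label{thm:approx}
For all $L\geq1$ and $A\geq0$ there is $K=K(G,G',L,A)$ with the following property. For every $(L,A)$-quasi-isometric embedding $f\colon G\to G'$ there is a $K$-bi-Lipschitz homeomorphism $F\colon G\to G'$ such that
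\[
\varrho'(F(x),f(x))\leq K\qquad\text{for all }x\in G.
\]
\end{thm}

\begin{thm}\label{thm:ext}
Let $Y\subset G$ be an $(s,S)$-Delone set. Then every $L$-bi-Lipschitz mapping $Y\to G'$ extends to a $K$-bi-Lipschitz homeomorphism $G\to G'$, where $K=K(G,G',L,s,S)$.
\end{thm}

Questions of the type answered by Theorem~\ref{thm:approx} have been studied in dimensions at least five by surgery on manifolds of bounded geometry \cite{Att}. Our argument needs no surgery theory. It also covers dimension four, where a homeomorphism of manifolds cannot in general be replaced by a bi-Lipschitz one \cite{DS}.

\begin{cor}\label{cor:qi}
Two connected, simply connected nilpotent Lie groups are quasi-isometric if and only if they are bi-Lipschitz homeomorphic.
\end{cor}

The corresponding statement for lattices in these groups is false, by a recent example of Burago \cite{Bur}. A well-known conjecture predicts that quasi-isometric groups as in Corollary~\ref{cor:qi} are even isomorphic; a proof is claimed in the preprint \cite{Das}, which we do not use. That conjecture would imply the corollary, but it does not address the approximation of a given quasi-isometry.

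\subsection{Structure of the paper}

Section~\ref{sec:local} is devoted to step (A$'$), which takes the following form. The term $\lambda$-embedding is defined below.

\begin{thm}\label{thm:local}
Let $L\geq1$, $A\geq0$ and $\delta>0$. For every sufficiently large $T$ there is $\lambda\geq1$ with the following property. For every $(L,A)$-quasi-isometric embedding $f\colon G\to G'$ and every $z\in G$ there is a $\lambda$-embedding $\phi_z\colon B(z,6T)\to G'$ such that
\[
\varrho'(\phi_z(x),f(x))\leq\delta T\qquad\text{for all }x\in B(z,6T).
\]
\end{thm}

In Section~\ref{sec:glue} we perform step (B$'$) and obtain Theorem~\ref{thm:approx} and Corollary~\ref{cor:qi}. Section~\ref{sec:ext} contains step (C$'$) and completes the proofs of Theorems~\ref{thm:ext} and~\ref{thm:main}. Section~\ref{sec:examples} gives examples showing that the hypotheses of Theorem~\ref{thm:main} are needed.

A reader interested only in Theorem~\ref{thm:main} may take $G=G'=\R^d$ throughout. All the distances below are then Euclidean, and Theorems~\ref{thm:lipapprox} and~\ref{thm:pansu} are not needed.

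\subsection{Notation and preliminaries}

\paragraph{Sets}
The Euclidean norm is denoted by $\|\cdot\|$. In a metric space, $B(x,r)$ and $\overline B(x,r)$ are the open and closed balls, and $C^{+r}=\bigcup_{x\in C}B(x,r)$. Balls in $\R^d$ are Euclidean. A set is \emph{$s$-separated} if its distinct points are at distance at least $s$. It is an \emph{$(s,S)$-Delone set} if it also meets every closed ball of radius $S$.

If $Z$ is countable and each ball $B(z,r)$, $z\in Z$, contains at most $N$ points of $Z$, then greedy colouring partitions $Z$ into $N$ sets that are $r$-separated. We call these sets \emph{colour classes}.

\paragraph{Mappings}
A mapping is \emph{$L$-bi-Lipschitz} if it multiplies every distance by a factor in $[1/L,L]$; it need not be surjective. The \emph{displacement} of a mapping $h$ from a subset of a metric space into that space is the supremum of the distances between $x$ and $h(x)$.

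Let $h$ be an injective mapping from an open subset of a Riemannian manifold into a Riemannian manifold of the same dimension. We call $h$ a \emph{$\lambda$-embedding} if each point has a neighbourhood on which $h$ is $\lambda$-bi-Lipschitz, and a \emph{LIP embedding} if this holds with $\lambda$ depending on the point. On a relatively compact open subset of its domain, a LIP embedding is a $\lambda$-embedding for some $\lambda$.

These mappings are open, by invariance of domain. Thus the inverse of a $\lambda$-embedding is a $\lambda$-embedding, and constants multiply under composition. A proper $\lambda$-embedding $G\to G'$ is a $\lambda$-bi-Lipschitz homeomorphism. Indeed, its image is open and closed, and the local Lipschitz bounds for it and its inverse add up along geodesics.

We use two theorems of Sullivan \cite{Sul}. Detailed proofs, including the control of the constants, are given by Tukia and V\"ais\"al\"a \cite{TV81}. The first is the Lipschitz counterpart of the Edwards--Kirby deformation theorem \cite{EK}. It holds in every dimension, including four.

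\begin{thm}[\cite{Sul}; {\cite[Section 3]{TV81}}]\label{thm:sullivan}
Let $U\subseteq\R^d$ be open, let $P,P'\subset U$ be compact with $P\subset\operatorname{int}P'$, and let $\eps>0$. There is $\delta>0$ such that for every $\lambda\geq1$ there is $\lambda'\geq1$ with the following property. If $h\colon U\to\R^d$ is a $\lambda$-embedding with displacement at most $\delta$, then there is a $\lambda'$-embedding $h_1\colon U\to\R^d$ with displacement at most $\eps$ that equals the identity on $P$ and equals $h$ on $U\setminus P'$.
\end{thm}

\begin{thm}[\cite{Sul}; {\cite[Section 4]{TV81}}]\label{thm:lipapprox}
If $d\neq4$, then every homeomorphism of $\R^d$ is a limit, uniformly on compact sets, of LIP embeddings $\R^d\to\R^d$.
\end{thm}

\paragraph{Groups}
Identify the Lie algebra $\mathfrak g$ of $G$ with $\R^d$, and let $\mathfrak g=\mathfrak g^1\supseteq\mathfrak g^2\supseteq\cdots$ be its lower central series. Choose subspaces $E_i$ with $\mathfrak g^i=E_i\oplus\mathfrak g^{i+1}$, and let $\Delta_T$ be the linear mapping that multiplies $E_i$ by $T^i$. For $z\in G$ and $T>0$ define a diffeomorphism $\chi_{z,T}\colon\R^d\to G$ and a distance $\varrho_T$ on $\R^d$ by
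\[
\chi_{z,T}(u)=z\exp(\Delta_Tu),\qquad
\varrho_T(u,v)=T^{-1}\varrho(\chi_{z,T}(u),\chi_{z,T}(v)).
\]
By left-invariance, $\varrho_T$ does not depend on $z$. When $G=\R^d$ we have $\chi_{z,T}(u)=z+Tu$. Let $G_\infty=(\R^d,*)$ be the associated Carnot group in exponential coordinates, with layers $E_i$ and dilations $\Delta_T$. Primes denote the same objects for $G'$.

\begin{thm}[Pansu]\label{thm:pansu}\leavevmode
\begin{enumerate}[(i)]
\item \textup{(\cite{Pan83}; see also \cite{Bre})} As $T\to\infty$, the distances $\varrho_T$ converge uniformly on compact subsets of $\R^d\times\R^d$ to a Carnot--Carath\'eodory distance $\varrho_\infty$ on $G_\infty$. This distance induces the usual topology, and its closed balls are compact.
\item \textup{(\cite{Pan89})} Let $g\colon(G_\infty,\varrho_\infty)\to(G'_\infty,\varrho'_\infty)$ be a bi-Lipschitz homeomorphism. For almost every $x$ there is a group isomorphism $Dg(x)\colon G_\infty\to G'_\infty$, commuting with dilations, such that
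\[
\varrho'_\infty\bigl(g(x*v),\,g(x)*Dg(x)v\bigr)=o(\varrho_\infty(0,v))\qquad\text{as }v\to0.
\]
\end{enumerate}
\end{thm}

We record three properties of the charts.
\begin{enumerate}[(P1)]
\item Given $r>0$, for all large $T$ we have $\{u:\varrho_T(0,u)\leq r\}\subseteq\{u:\varrho_\infty(0,u)\leq r+1\}$.
\item Given a compact set $Q\subset\R^d$ and $a>0$, there is $b>0$ such that for all large $T$ and all $u,v\in Q$,
\[
\|u-v\|\leq b\ \Longrightarrow\ \varrho_T(u,v)<a,
\qquad
\varrho_T(u,v)\leq b\ \Longrightarrow\ \|u-v\|<a.
\]
\item For fixed $T$, the chart $\chi_{z,T}$ is bi-Lipschitz on each bounded subset of Euclidean space, with a constant independent of $z$.
\end{enumerate}
For (P1), the set on the left is connected and contains $0$, and for large $T$ it misses the compact set $\{u:\varrho_\infty(0,u)=r+1\}$. Property (P2) follows from the uniform convergence, since the identity of $Q$ is uniformly continuous in both directions between $\|\cdot\|$ and $\varrho_\infty$. Property (P3) holds because the charts are diffeomorphisms that differ by isometries of $G$.

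\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

The limits in step (A$'$) are bi-Lipschitz for the distances $\varrho_\infty$ and $\varrho'_\infty$. We first approximate them by mappings that are locally bi-Lipschitz in the Euclidean sense. The argument with cosets used in dimension four is a known one; compare \cite{Xie}.

\begin{lemma}\label{lem:cone}
Every bi-Lipschitz homeomorphism $g\colon(\R^d,\varrho_\infty)\to(\R^d,\varrho'_\infty)$ is a limit, uniformly on compact sets, of LIP embeddings $\R^d\to\R^d$.
\end{lemma}

\begin{proof}
If both groups are abelian, then both distances come from norms and $g$ is itself a LIP embedding. If $d\neq4$, apply Theorem~\ref{thm:lipapprox}.

In the remaining case $d=4$, and $G_\infty$ and $G'_\infty$ are isomorphic by Theorem~\ref{thm:pansu}(ii), so neither is abelian. Their layers have dimensions $(3,1)$ or $(2,1,1)$. Let $k$ be the number of layers and, using the bracket of $G_\infty$, put
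\[
\ell=\{X\in E_1:[X,E_{k-1}]=0\}.
\]
This is the kernel of a non-zero skew form on a three-dimensional space in the first case, and of a non-zero functional on a two-dimensional space in the second. Hence $\ell=\R X$ is a line. Each $Dg(x)$ preserves layers and brackets, so it maps $\ell$ onto the corresponding line $\ell'$.

By Fubini's theorem, on almost every coset $x*\ell$ the differential exists at almost every point. For such a coset, the curve $t\mapsto g(x*tX)$ is locally Lipschitz in the Euclidean sense, because the Euclidean distance is locally bounded by a multiple of $\varrho'_\infty$. By the same bound and Theorem~\ref{thm:pansu}(ii), its velocity is almost everywhere tangent to the left cosets of $\ell'$. The curve therefore stays in one such coset. By continuity, $g$ maps every left coset of $\ell$ into a left coset of $\ell'$. The same reasoning applies to $g^{-1}$.

Choose a hyperplane complementary to $\ell$ that contains $E_2,\dots,E_k$. It is an ideal, so $(u,t)\mapsto u*tX$, with $u$ in this hyperplane, gives smooth coordinates $\R^3\times\R$ on $G_\infty$. In these coordinates, and the analogous ones on $G'_\infty$,
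\[
g(u,t)=(\alpha(u),\beta(u,t)),
\]
where $\alpha$ is a homeomorphism of $\R^3$, and $\beta$ is continuous and strictly monotone in $t$. The sign of $\beta(u,1)-\beta(u,0)$ is constant, so we may assume that $\beta$ increases in $t$ for every $u$.

Approximate $\alpha$ by a LIP embedding $\widetilde\alpha$, using Theorem~\ref{thm:lipapprox} in dimension three. Mollify $\beta$ and add a small positive multiple of $t$, to obtain a smooth approximation $\widetilde\beta$ with $\partial_t\widetilde\beta$ bounded below by a positive constant. Then $(u,t)\mapsto(u,\widetilde\beta(u,t))$ is a diffeomorphism. Following it by $\widetilde\alpha\times\mathrm{id}$ gives a LIP embedding as close to $g$ as we wish on any given compact set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\mathcal B$ be the set of $L$-bi-Lipschitz mappings $(\R^d,\varrho_\infty)\to(\R^d,\varrho'_\infty)$ that fix $0$. Each is continuous, injective and proper, and so is a homeomorphism of $\R^d$ by invariance of domain.

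Put $Q=\{u:\varrho_\infty(0,u)\leq7\}$. By the Arzel\`a--Ascoli theorem, the restrictions of the members of $\mathcal B$ to $Q$ form a totally bounded family. Lemma~\ref{lem:cone} then gives a finite set $\mathcal M$ of LIP embeddings $\R^d\to\R^d$ such that
\begin{equation}\label{eq:net}
\min_{m\in\mathcal M}\ \sup_{u\in Q}\varrho'_\infty(g(u),m(u))\leq\delta/2\qquad\text{for every }g\in\mathcal B.
\end{equation}
For an $(L,A)$-quasi-isometric embedding $f$, a point $z\in G$ and $T>0$, define the rescaling
\[
f_{z,T}=(\chi'_{f(z),T})^{-1}\circ f\circ\chi_{z,T}.
\]
In the Euclidean case $f_{z,T}(u)=T^{-1}(f(z+Tu)-f(z))$. In general $f_{z,T}(0)=0$ and
\begin{equation}\label{eq:rescaled}
L^{-1}\varrho_T(u,v)-A/T\leq\varrho'_T(f_{z,T}(u),f_{z,T}(v))\leq L\varrho_T(u,v)+A/T.
\end{equation}

\begin{claim}\label{claim:scale}
There is $T_0$ such that for all $T\geq T_0$ and all $f$ and $z$, some $m\in\mathcal M$ satisfies
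\[
\varrho'_T(f_{z,T}(u),m(u))\leq\delta\qquad\text{for all }u\in Q.
\]
\end{claim}

\begin{proof}
Suppose not. Then there are $T_n\to\infty$ and rescalings $g_n=(f_n)_{z_n,T_n}$ for which no $m\in\mathcal M$ has this property. Let $Q_1\subset\R^d$ be any compact set. By \eqref{eq:rescaled} and (P1) for $G'$, the sets $g_n(Q_1)$ lie in one compact set for all large $n$. Hence Theorem~\ref{thm:pansu}(i) turns \eqref{eq:rescaled} into
\begin{equation}\label{eq:almost}
L^{-1}\varrho_\infty(u,v)-o(1)\leq\varrho'_\infty(g_n(u),g_n(v))\leq L\varrho_\infty(u,v)+o(1)
\end{equation}
as $n\to\infty$, uniformly for $u,v\in Q_1$.

By a diagonal argument we may assume that $g_n$ converges at every point of $\mathbb Q^d$. The limit is $L$-bi-Lipschitz by \eqref{eq:almost}, so it extends to some $g\in\mathcal B$. Given $a>0$, cover $Q$ by finitely many $\varrho_\infty$-balls of radius $a$ with rational centres. The upper bound in \eqref{eq:almost} gives
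\[
\limsup_{n\to\infty}\ \sup_{u\in Q}\varrho'_\infty(g_n(u),g(u))\leq2La.
\]
Thus $g_n\to g$ uniformly on $Q$. Choose $m$ for $g$ according to \eqref{eq:net}. Since $\varrho'_{T_n}\to\varrho'_\infty$ uniformly on compact sets, we have $\varrho'_{T_n}(g_n(u),m(u))\leq\delta$ on $Q$ for all large $n$. This is a contradiction.
\end{proof}

Let $T\geq T_0$ be so large that $B(z,6T)\subseteq\chi_{z,T}(Q)$, which is possible by (P1). Given $f$ and $z$, take $m$ from Claim~\ref{claim:scale} and set
\begin{equation}\label{eq:model}
\phi_z=\chi'_{f(z),T}\circ m\circ\chi_{z,T}^{-1}\qquad\text{on }B(z,6T).
\end{equation}
Then $\phi_z$ is within $\delta T$ of $f$. Since $\mathcal M$ is finite and $Q$ is compact, (P3) shows that $\phi_z$ is a $\lambda$-embedding with $\lambda$ independent of $f$ and $z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:approx}}\label{sec:glue}

We begin by putting Theorem~\ref{thm:sullivan} into the form of an extension statement.

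\begin{lemma}\label{lem:euclid}
Let $U\subseteq\R^d$ be open, $P\subset U$ compact and $\eps>0$. There is $\delta>0$ such that for every $\lambda$ there is $\lambda'$ with the following property. Every $\lambda$-embedding $h\colon U\to\R^d$ with displacement at most $\delta$ agrees on $P$ with a $\lambda'$-bi-Lipschitz homeomorphism $H$ of $\R^d$ with displacement at most $\eps$.
\end{lemma}

\begin{proof}
Choose a compact neighbourhood $P'\subset U$ of $P$, and apply Theorem~\ref{thm:sullivan} with $\eps/2$. We may assume that $\delta\leq\eps/2$. Given $h$, take $h_1$ from that theorem and define
\[
H=h\circ h_1^{-1}\ \text{ on }h_1(U),\qquad H=\mathrm{id}\ \text{ on }\R^d\setminus h_1(P').
\]
These two open sets cover $\R^d$, and the definitions agree on their intersection $h_1(U\setminus P')$. We have $H=h$ on $P$, and $H$ has displacement at most $\eps$. So $H$ is a proper local homeomorphism of $\R^d$. It is therefore a covering map, and hence a homeomorphism. Its local bi-Lipschitz constants are bounded by the product of the constants of $h$ and $h_1$, and so the same bound holds globally.
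\end{proof}

The next lemma transfers this to large balls in $G$. What matters is that $\delta$ depends neither on $T$ nor on $\lambda$. The constant $\lambda'$ may depend on both.

\begin{lemma}\label{lem:extend}
Let $\eta,\eps\in(0,1]$. There is $\delta=\delta(\eta,\eps)>0$ such that for every sufficiently large $T$ and every $\lambda$ there is $\lambda'$ with the following property. Let $z\in G$ and $C\subseteq B(z,3T)$, and let $h\colon C^{+\eta T}\to G$ be a $\lambda$-embedding with displacement at most $\delta T$. Then there is a $\lambda'$-embedding $H\colon B(z,3T)\to G$ with displacement at most $\eps T$ such that $H=h$ on $C$.
\end{lemma}

\begin{proof}
If $C$ is empty, take the identity. Otherwise write $\chi=\chi_{z,T}$. By (P1) there is $R$ such that $\chi^{-1}(B(z,5T))\subseteq B(0,R)$ for all large $T$. Put $Q=\overline B(0,R+1)$. By (P2) there is $b\in(0,1)$ such that, for all large $T$,
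\begin{equation}\label{eq:b}
u,v\in Q,\quad\|u-v\|\leq b\quad\Longrightarrow\quad\varrho_T(u,v)<\min\{\eta,\eps\}.
\end{equation}

Fix a grid of closed cubes of diameter $b/3$. Let $P$ be the union of the cubes that meet $\chi^{-1}(C)$, and let $U=P^{+b/3}$. Then $U\subseteq Q$, and $\chi(U)\subseteq C^{+\eta T}$ by \eqref{eq:b}. Only finitely many cubes meet $B(0,R)$, so only finitely many pairs $(P,U)$ occur as $z$, $T$ and $C$ vary. Apply Lemma~\ref{lem:euclid} to each pair, with $b$ in place of $\eps$, and let $\delta_1>0$ be the least of the resulting tolerances. By (P2), choose $\delta\in(0,1)$ such that, for all large $T$, points of $Q$ at $\varrho_T$-distance at most $\delta$ are at Euclidean distance less than $\delta_1$.

Now let $h$ be as in the statement. Both its domain and its image lie in $B(z,5T)$. Hence $\chi^{-1}\circ h\circ\chi$ has Euclidean displacement at most $\delta_1$ on $U$. By (P3) it is a $c\lambda$-embedding, where $c$ may depend on $T$ but not on $z$, $C$ or $h$. Lemma~\ref{lem:euclid} provides a homeomorphism $\widetilde H$ of $\R^d$ that agrees with it on $P$ and has displacement at most $b$.

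Set $H=\chi\circ\widetilde H\circ\chi^{-1}$ on $B(z,3T)$. Then $H=h$ on $C$, and $H$ has displacement at most $\eps T$ by \eqref{eq:b}. By (P3) and the finiteness of the set of pairs $(P,U)$, it is a $\lambda'$-embedding with $\lambda'$ independent of $z$, $C$ and $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We first choose the constants, none of which will depend on $f$.

There is $N\in\N$ such that, for all large $T$, a $T$-separated subset of $G$ has at most $N$ points in any ball $B(z,6T)$. Indeed, by (P1) and Theorem~\ref{thm:pansu}(i), the images of these points under $\chi_{z,T}^{-1}$ lie in the compact set $\{u:\varrho_\infty(0,u)\leq7\}$ and are $\frac12$-separated for $\varrho_\infty$.

Put $\eta=1/N$ and $\eps_N=1/(6L)$. With $\delta(\cdot,\cdot)$ from Lemma~\ref{lem:extend}, define
\begin{equation}\label{eq:eps}
\eps_{k-1}=\min\left\{\frac{\eps_k}{3},\ \frac1{6L}\,\delta\Bigl(\eta,\frac{\eps_k}{3L}\Bigr)\right\},\qquad k=N,\dots,1.
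\end{equation}
Now fix $T$ so large that the bound $N$ is valid, that $A\leq\eps_0T$, that Theorem~\ref{thm:local} holds with $\delta=\eps_0$, and that Lemma~\ref{lem:extend} holds for each of the $N$ pairs $(\eta,\eps_k/(3L))$. Let $\lambda$ be the constant from Theorem~\ref{thm:local}.

Choose a maximal $T$-separated set $Z\subset G$, and partition it into $6T$-separated colour classes $Z_1,\dots,Z_N$. For $0\leq k\leq N$ put $r_k=(2-k\eta)T$ and
\[
V_k=\bigcup_{j\leq k}\ \bigcup_{z\in Z_j}B(z,r_k),\qquad
W_k=\bigcup_{j<k}\ \bigcup_{z\in Z_j}B(z,r_k).
\]
Then $V_0=\varnothing$, and $V_N=G$ by the maximality of $Z$. For $k\geq1$ we have
\begin{equation}\label{eq:sets}
W_k^{+\eta T}\subseteq V_{k-1},\qquad V_k=W_k\cup\bigcup_{z\in Z_k}B(z,r_k).
\end{equation}

Let $f$ be an $(L,A)$-quasi-isometric embedding, and let $\phi_z$, $z\in Z$, be its local models from Theorem~\ref{thm:local}. We construct, by induction on $k$, a $\lambda_k$-embedding $F_k\colon V_k\to G'$ such that
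\begin{equation}\label{eq:close}
\varrho'(F_k(x),f(x))\leq\eps_kT\qquad\text{for all }x\in V_k,
\end{equation}
with $\lambda_k$ independent of $f$. For $k=0$ take the empty mapping and $\lambda_0=1$. Suppose that $F_{k-1}$ has been constructed, and fix $z\in Z_k$.

\begin{claim}\label{claim:transition}
The mapping $h_z=\phi_z^{-1}\circ F_{k-1}$ is defined on $V_{k-1}\cap B(z,4T)$. It is a $\lambda\lambda_{k-1}$-embedding of this set, with displacement at most $6L\eps_{k-1}T$.
\end{claim}

\begin{proof}
Write $e=\eps_{k-1}T$, so that $A\leq\eps_0T\leq e$ and $6Le\leq T$. Let $x\in V_{k-1}\cap B(z,4T)$ and $\Omega=B(x,6Le)$. The closure of $\Omega$ is a compact subset of $B(z,6T)$. For $y\in\partial\Omega$,
\[
\varrho'(\phi_z(x),\phi_z(y))\geq\varrho'(f(x),f(y))-2e\geq6e-A-2e\geq3e.
\]
The set $\phi_z(\Omega)$ is open and its boundary lies in $\phi_z(\partial\Omega)$. The connected ball $B(\phi_z(x),3e)$ meets $\phi_z(\Omega)$ and misses its boundary, so it is contained in $\phi_z(\Omega)$. Finally, $\varrho'(F_{k-1}(x),\phi_z(x))\leq2e$ by \eqref{eq:close}. Hence $h_z(x)$ is defined and lies in $\Omega$. The constant $\lambda\lambda_{k-1}$ comes from composing the two embeddings.
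\end{proof}

Let $C=W_k\cap B(z,3T)$. By \eqref{eq:sets}, we have $C^{+\eta T}\subseteq V_{k-1}\cap B(z,4T)$. In view of Claim~\ref{claim:transition} and \eqref{eq:eps}, Lemma~\ref{lem:extend} gives a $\lambda'$-embedding $H_z\colon B(z,3T)\to G$ that agrees with $h_z$ on $C$ and has displacement at most $\eps_kT/(3L)$. Here $\lambda'$ is independent of $z$ and $f$. The image of $H_z$ lies in $B(z,4T)$, so we may define
\[
\psi_z=\phi_z\circ H_z\colon B(z,3T)\to G'.
\]
This is a $\lambda\lambda'$-embedding that agrees with $F_{k-1}$ on $W_k\cap B(z,3T)$. For $x\in B(z,3T)$,
\begin{equation}\label{eq:psi}
\begin{split}
\varrho'(\psi_z(x),f(x))
&\leq\varrho'\bigl(\phi_z(H_z(x)),f(H_z(x))\bigr)+\varrho'\bigl(f(H_z(x)),f(x)\bigr)\\
&\leq\eps_0T+\tfrac13\eps_kT+A\leq\eps_kT.
\end{split}
\end{equation}

Define $F_k=F_{k-1}$ on $W_k$, and $F_k=\psi_z$ on $B(z,r_k)$ for each $z\in Z_k$. The balls $B(z,3T)$, $z\in Z_k$, are pairwise disjoint. Hence $F_k$ is well defined and
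\begin{equation}\label{eq:agree}
F_k=\psi_z\qquad\text{on }V_k\cap B(z,3T),\quad z\in Z_k.
\end{equation}
It satisfies \eqref{eq:close} by \eqref{eq:psi} and the induction hypothesis. The sets used to define it are open, so it is locally $\lambda_k$-bi-Lipschitz with $\lambda_k=\max\{\lambda_{k-1},\lambda\lambda'\}$.

It remains to check that $F_k$ is injective. If $F_k(x)=F_k(y)$, then \eqref{eq:close} gives
\[
\varrho(x,y)\leq L(2\eps_kT+A)\leq3L\eps_kT\leq T/2.
\]
If one of the two points lies in $B(z,r_k)$ for some $z\in Z_k$, then both lie in $B(z,3T)$, and $x=y$ by \eqref{eq:agree}. Otherwise both lie in $W_k$, and $x=y$ because $F_{k-1}$ is injective. This completes the induction.

The mapping $F=F_N$ is a $\lambda_N$-embedding of all of $G$. It is within $\eps_NT$ of a quasi-isometric embedding, so it is proper. Therefore $F$ is a $\lambda_N$-bi-Lipschitz homeomorphism onto $G'$, and we take $K=\max\{\lambda_N,\eps_NT\}$.
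\end{proof}

\begin{remark}
For $G=G'=\R^d$, the qualitative form of Theorem~\ref{thm:sullivan} suffices, in which $h$ and $h_1$ are LIP embeddings and no constants are specified. This follows from the finiteness device used in \cite{TV82}. Take $Z=(T/\sqrt d)\Z^d$, with the $N=(6d)^d$ cosets of $6dZ$ as colour classes. Apply Theorem~\ref{thm:local} with $\eps_0/2$, and round $f(z)$ in \eqref{eq:model} to a nearest point $w_z\in\Z^d$. For large $T$ this gives admissible models $\phi_z(x)=w_z+Tm_z((x-z)/T)$ with $m_z\in\mathcal M$.

Call $\psi_z(z+\cdot)-w_z$ the \emph{type} of $z$. For $z\in Z_k$, the mapping $h_z(z+\cdot)-z$ is determined by $k$, by $m_z$, and by the types and the bounded integer vectors $w_{z'}-w_z$ of the points $z'\in Z\cap B(z,6T)$ of earlier colours. Use the same extension whenever the same mapping occurs. By induction on $k$, only finitely many types arise as $z$ and $f$ vary, and this bounds $\lambda_k$.
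\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
A quasi-isometry induces a homeomorphism of asymptotic cones. By Theorem~\ref{thm:pansu}(i) these cones are $G_\infty$ and $G'_\infty$, so quasi-isometric groups have the same dimension $d$. If $d\geq2$, apply Theorem~\ref{thm:approx}. If $d\leq1$, the groups are isometric. The converse is immediate.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:ext}}\label{sec:ext}

Theorem~\ref{thm:approx} sends each point of a Delone set to within a bounded distance of its prescribed image. We now remove this error, starting with one point at a time. It is here that we need $d\geq2$.

\begin{lemma}\label{lem:move}
Let $\sigma,D>0$. There are $R$ and $\lambda$, depending only on $G$, $\sigma$ and $D$, with the following property. Let $X\subset G$ be $\sigma$-separated, and let $a,b\in X$ be distinct with $\varrho(a,b)\leq D$. Then there is a $\lambda$-bi-Lipschitz homeomorphism of $G$ that sends $a$ to $b$, fixes each point of $X\setminus\{a,b\}$ and is the identity outside $B(a,R)$.
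\end{lemma}

\begin{proof}
First let $G=\R^d$, and put $r=\sigma/4\leq D/4$. The balls $\overline B(x,r)$, $x\in X$, are pairwise disjoint. Whenever the segment $[a,b]$ crosses $B(x,r)$ for some $x\in X\setminus\{a,b\}$, replace the chord by a shortest arc on the boundary sphere. This is possible because $d\geq2$. We obtain a path from $a$ to $b$ of length at most $2D$ that stays at distance at least $r$ from $X\setminus\{a,b\}$.

Let $n=\lceil4D/r\rceil$, and choose points $a=c_0,\dots,c_n=b$ on this path with $\|c_i-c_{i-1}\|\leq r/2$. Define
\[
\Phi_i(u)=u+\max\left\{0,\,1-\frac{\|u-c_{i-1}\|}{r}\right\}(c_i-c_{i-1}).
\]
Since $\Phi_i-\mathrm{id}$ is $\frac12$-Lipschitz, $\Phi_i$ is a $2$-bi-Lipschitz homeomorphism. It sends $c_{i-1}$ to $c_i$ and is the identity outside $B(c_{i-1},r)$. So $\Phi_n\circ\dots\circ\Phi_1$ has the required properties, with $\lambda=2^n$ and $R=3D$.

For general $G$, use the chart $\chi=\chi_{a,1}$. There is $D'$, independent of $a$, with $\chi^{-1}(\overline B(a,D))\subseteq\overline B(0,D')$. By (P3), the chart is $c$-bi-Lipschitz on $\overline B(0,4D')$ with $c$ independent of $a$. Apply the Euclidean case to the $(\sigma/c)$-separated set $\chi^{-1}(X)\cap\overline B(0,4D')$ and its points $0$ and $\chi^{-1}(b)$. The resulting homeomorphism is the identity outside $B(0,3D')$, and its conjugate by $\chi$ has the required properties.
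\end{proof}

\begin{prop}\label{prop:bounded}
Let $Y\subset G$ be $s$-separated. Let $p\colon Y\to G$ be injective with displacement at most $D$, and suppose that $p(Y)$ is $s$-separated. Then $p$ extends to a $K$-bi-Lipschitz homeomorphism of $G$, where $K=K(G,s,D)$.
\end{prop}

\begin{proof}
\emph{Case 1: $\varrho(y,p(y'))\geq s$ for all $y,y'\in Y$.}
Then $X=Y\cup p(Y)$ is a disjoint union and is $s$-separated. For each $y\in Y$, let $\Phi_y$ be the homeomorphism given by Lemma~\ref{lem:move} for $X$, $a=y$ and $b=p(y)$. By comparing volumes, the number of points of $Y$ in a ball of radius $3R$ is at most some $n=n(G,s,R)$. Partition $Y$ into $3R$-separated colour classes $Y_1,\dots,Y_n$.

Let $\Psi_i$ equal $\Phi_y$ on $B(y,R)$ for each $y\in Y_i$, and equal the identity elsewhere. Each $\Phi_y$ maps $B(y,R)$ onto itself, and these balls are at distance at least $R$ from one another. Hence $\Psi_i$ is a $\lambda$-bi-Lipschitz homeomorphism. It sends $y$ to $p(y)$ if $y\in Y_i$, and it fixes both $y$ and $p(y)$ if $y\in Y\setminus Y_i$. Thus $\Psi_n\circ\dots\circ\Psi_1$ is a $\lambda^n$-bi-Lipschitz extension of $p$.

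\smallskip
\emph{Case 2: the general case.}
For $y\in Y$, consider the points at distances $s/8$ and $3s/8$ from $y$ along a geodesic ray. At least one of them is at distance at least $s/8$ from $p(Y)$. Otherwise each would be at distance less than $s/8$ from a point of $p(Y)$. Those two points of $p(Y)$ would be less than $s/2$ apart, and hence equal, which is impossible since the points on the ray are $s/4$ apart.

Let $q(y)$ be a point chosen in this way. Then $q$ is injective, and $q(Y)$ is $(s/4)$-separated and at distance at least $s/8$ from both $Y$ and $p(Y)$. So Case~1 applies to $q$ and to $p\circ q^{-1}$, with $s/8$ and $D+s$ in place of $s$ and $D$. The composition of the two extensions extends $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $g\colon Y\to G'$ be $L$-bi-Lipschitz, and let $\pi\colon G\to Y$ send each point to a nearest point of $Y$. Then $\pi$ has displacement at most $S$, so $g\circ\pi$ is an $(L,2LS)$-quasi-isometric embedding. Theorem~\ref{thm:approx} gives a $K_1$-bi-Lipschitz homeomorphism $F\colon G\to G'$ within distance $K_1$ of $g\circ\pi$, where $K_1=K_1(G,G',L,S)$.

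The mapping $p=F^{-1}\circ g\colon Y\to G$ is injective and has displacement at most $K_1^2$. Both $Y$ and $p(Y)$ are $s/(K_1L)$-separated. By Proposition~\ref{prop:bounded}, $p$ extends to a $K_2$-bi-Lipschitz homeomorphism $\Psi$ of $G$, where $K_2$ depends only on $G$, $s$, $L$ and $K_1$. Then $F\circ\Psi$ is a $K_1K_2$-bi-Lipschitz homeomorphism that extends $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given an $L$-bi-Lipschitz mapping $g\colon Y\to\R^d$, apply Theorem~\ref{thm:ext} with $G=G'=\R^d$ to the mapping $x\mapsto s^{-1}g(sx)$ on the $(1,S/s)$-Delone set $s^{-1}Y$. If $F$ is the resulting extension, then $x\mapsto sF(x/s)$ extends $g$ and has the same bi-Lipschitz constant.
\end{proof}

\section{Mappings with no bi-Lipschitz extension}\label{sec:examples}

In this section $d\geq2$, and $e_1,\dots,e_d$ is the standard basis of $\R^d$. The first two examples show that Theorem~\ref{thm:main} needs both conditions in the definition of a Delone set.

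\begin{example}
Let $Y$ consist of the origin, the unit sphere and the points of $\Z^d$ of norm at least $4$. This set meets every sufficiently large ball. The mapping that sends $0$ to $2e_1$ and fixes the rest of $Y$ is bi-Lipschitz. No homeomorphism of $\R^d$ extends it, because a homeomorphism that fixes the unit sphere preserves the unit ball.
\end{example}

\begin{example}
Let $X=\{x\in\R^d:x_1x_2=0\}$, a union of four half-hyperplanes, and let $Y=X\cap\Z^d$, which is $1$-separated. Let $\tau\colon X\to X$ exchange the first two coordinates of $x$ when $x_1+x_2\geq0$, and fix $x$ otherwise. This mapping permutes the four half-hyperplanes isometrically and fixes their common boundary, so it is bi-Lipschitz.

Suppose that a bi-Lipschitz homeomorphism $F$ extends $\tau|_Y$. A subsequence of the mappings $x\mapsto F(nx)/n$ converges to a bi-Lipschitz homeomorphism, and this limit extends $\tau$ because $\tau$ commutes with dilations. The hyperplane $\Pi=\{x_2=0\}$ separates $e_2$ from $-e_2$. However, their images $e_1$ and $-e_2$ are joined by a segment that misses $\tau(\Pi)$. This is a contradiction.
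\end{example}

The last example concerns the Lipschitz, pointwise co-Lipschitz bijections studied in \cite{BD}. For this larger class, even an injective Lipschitz extension may fail to exist.

\begin{example}
Let $g^{(d)}\colon\Z^d\to\Z^d$ be the folding bijection of \cite[Section 5]{BD} with parameters $N_i=2^i$. It is shown there to be Lipschitz and pointwise co-Lipschitz. By its definition, it agrees with an affine mapping with linear part $\operatorname{diag}(3,1,\dots,1)$ on the lattice points of arbitrarily large balls. The same is true for the linear part $\operatorname{diag}(-3,1,\dots,1)$.

Let $F\colon\R^d\to\R^d$ be any Lipschitz extension of $g^{(d)}$. On each of these balls $F$ is within a fixed distance of the corresponding affine mapping $\Lambda$. If the ball is large enough, the straight-line homotopy shows that the degree of $F$ on it, at the image of its centre under $\Lambda$, is the sign of the determinant of $\Lambda$. Both signs occur. An injective continuous mapping of $\R^d$ has a constant orientation, so $F$ is not injective.
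\end{example}

\begin{thebibliography}{99}

\bibitem{Adi} F. Adiceam, Open problems and conjectures related to the theory of mathematical quasicrystals, \emph{Arnold Math. J.} 2 (2016), 579--592.

\bibitem{ATV} P. Alestalo, D. A. Trotsenko and J. V\"ais\"al\"a, Linear bilipschitz extension property, \emph{Siberian Math. J.} 44 (2003), 959--968.

\bibitem{Att} O. Attie, Quasi-isometry classification of some manifolds of bounded geometry, \emph{Math. Z.} 216 (1994), 501--527.

\bibitem{BD} A. Bhat and M. Dymond, Non-rectifiable Delone sets under pointwise co-Lipschitz bijections, arXiv:2608.17637.

\bibitem{Bre} E. Breuillard, Geometry of locally compact groups of polynomial growth and shape of large balls, \emph{Groups Geom. Dyn.} 8 (2014), 669--732.

\bibitem{Bur} D. Burago, Quasi-isometric lattices that are not bi-Lipschitz equivalent, arXiv:2611.39122.

\bibitem{BK} D. Burago and B. Kleiner, Separated nets in Euclidean space and Jacobians of biLipschitz maps, \emph{Geom. Funct. Anal.} 8 (1998), 273--282.

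\bibitem{Das} K. Das, Integrable measure equivalence and Gromov's conjecture on nilpotent groups, arXiv:2611.12009.

\bibitem{DS} S. K. Donaldson and D. P. Sullivan, Quasiconformal 4-manifolds, \emph{Acta Math.} 163 (1989), 181--252.

\bibitem{DKLL} T. Dymarz, M. Kelly, S. Li and A. Lukyanenko, Separated nets in nilpotent groups, arXiv:1608.08572.

\bibitem{DK1} M. Dymond and V. Kalu\v{z}a, Planar bilipschitz extension from separated nets, arXiv preprint, 2024.

\bibitem{DK2} M. Dymond and V. Kalu\v{z}a, Extending bilipschitz mappings between separated nets, arXiv preprint, 2025.

\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971), 63--88.

\bibitem{McM} C. T. McMullen, Lipschitz maps and nets in Euclidean space, \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\bibitem{Nav} A. Navas, Une remarque \`a propos de l'\'equivalence bilipschitzienne entre des ensembles de Delone, \emph{C. R. Math. Acad. Sci. Paris} 354 (2016), 976--979.

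\bibitem{Pan83} P. Pansu, Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es, \emph{Ergodic Theory Dynam. Systems} 3 (1983), 415--445.

\bibitem{Pan89} P. Pansu, M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129 (1989), 1--60.

\bibitem{SS} Y. Smilansky and Y. Solomon, BiLipschitz and bounded displacement equivalence of Delone sets, arXiv:2609.01763.

\bibitem{Sul} D. Sullivan, Hyperbolic geometry and homeomorphisms, in \emph{Geometric Topology (Athens, Ga., 1977)}, Academic Press, 1979, 543--555.

\bibitem{TV81} P. Tukia and J. V\"ais\"al\"a, Lipschitz approximation and quasiconformal extension, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981), 303--342.

\bibitem{TV82} P. Tukia and J. V\"ais\"al\"a, Quasiconformal extension from dimension $n$ to $n+1$, \emph{Ann. of Math.} 115 (1982), 331--348.

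\bibitem{Xie} X. Xie, Quasiconformal maps on non-rigid Carnot groups, arXiv preprint, 2013.

\end{thebibliography}
\end{document}
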